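\documentclass[a4paper]{amsart}

\usepackage{mathtools, amssymb, hyperref}

\theoremstyle{plain}
\newtheorem{lma}{Lemma}[section]
\newtheorem{thm}[lma]{Theorem}
\newtheorem{cor}[lma]{Corollary}
\newtheorem{prp}[lma]{Proposition}
\theoremstyle{definition}
\newtheorem{pgr}[lma]{}
\newtheorem{dfn}[lma]{Definition}
\newtheorem{thmintro}{Theorem}
\renewcommand{\thethmintro}{\Alph{thmintro}}
\theoremstyle{remark}
\newtheorem{rmk}[lma]{Remark}

\newcommand{\TT}{\mathbb{T}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\calA}{\mathcal{A}}
\newcommand{\calB}{\mathcal{B}}
\newcommand{\Fp}{F_{\lambda}^{p}}
\newcommand{\andSep}{\quad\text{and}\quad}
\DeclareMathOperator{\supp}{supp}

\numberwithin{equation}{section}

\title{Rigidity of Fig\`a-Talamanca--Herz algebras}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{Primary 43A15, 43A22; Secondary 46B04, 47L10}

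\begin{document}

\begin{abstract}
We prove the $L^p$-version of Walter's theorem: for $1<p<\infty$ with $p\neq2$, the Fig\`a-Talamanca--Herz algebra $A_p(G)$ determines the locally compact group $G$.
So do the $p$-Fourier--Stieltjes algebra $B_p(G)$ and the algebra of $p$-Herz--Schur multipliers.
Every homomorphism $A_p(G)\to B_p(H)$ whose norm is below an explicit constant $\gamma_p>1$ is induced by a continuous affine map on an open coset.

The proofs recover the product of Moore-Penrose invertible partial isometries from the norms of linear combinations of four of them.
The same method shows that a finite group is determined by the Banach space $A_p(G)$, even up to a distortion that does not depend on the group.
\end{abstract}

\maketitle

\section{Introduction}

In 1972, Walter \cite{Wal} proved that two locally compact groups are topologically isomorphic as soon as their Fourier algebras are isometrically isomorphic, and he proved the same for Fourier--Stieltjes algebras.
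This is the dual form of Wendel's theorem on $L^1(G)$ from \cite{Wen}.
Since the product in the Fourier algebra $A(G)$ is pointwise, the group law has to be extracted from the norm.
Walter did this by applying Kadison's description of the isometries between $\mathrm{C}^*$-algebras \cite{Kad} to the group von Neumann algebra.

The theorem has been refined in several directions.
Extending work of Cohen on abelian groups \cite{Coh}, Ilie and Spronk \cite{IS} described the completely bounded homomorphisms $A(G)\to B(H)$ for amenable $G$, and Pham \cite{Pham} described the contractive ones for arbitrary $G$.
Kuznetsova and Roydor \cite{KR}, and then Ricard and Roydor \cite{RR}, replaced isometries by isomorphisms of small bound, as Kalton and Wood \cite{KW} had done for $L^1(G)$.

The $L^p$-counterpart of $A(G)$ is the algebra $A_p(G)$ of Fig\`a-Talamanca \cite{FT} and Herz \cite{Her71, Her73}, whose dual is the algebra of $p$-pseudomeasures.
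On the convolution side, Gardella and Thiel \cite{GT} proved the $L^p$-version of Wendel's theorem.
To our knowledge, it has remained open whether $A_p(G)$ determines $G$ for $p\neq2$.
The adjoint of an isometric isomorphism is only a \emph{linear} isometry between algebras of operators on $L^p$-spaces, so neither \cite{GT} nor Kadison's theorem applies to it.
We solve this problem for all locally compact groups.

\begin{thmintro}[See Corollary~\ref{cor:Walter}]
For every $p\in(1,\infty)\setminus\{2\}$ there is an explicit constant $\gamma_p>1$ with the following property.
If $G$ and $H$ are locally compact groups and $\Phi\colon A_p(G)\to A_p(H)$ is an algebra isomorphism with $\|\Phi\|<\gamma_p$, then there are $g_0\in G$ and an isomorphism of topological groups $\alpha\colon H\to G$ such that
\[
\Phi(u)(h)=u(g_0\alpha(h)) \qquad (u\in A_p(G),\ h\in H).
\]
In particular, $A_p(G)$ and $A_p(H)$ are isometrically isomorphic if and only if $G\cong H$.
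\end{thmintro}

No bound on $\Phi^{-1}$ is required, and no amenability or complete boundedness is assumed.
The conclusion is stronger than for $p=2$, where anti-isomorphisms of groups also occur.

A related idea appears in work of Gardella, Palmstr{\o}m and Thiel \cite{GPT}.
They reconstruct an ample groupoid from the inverse semigroup of Moore-Penrose invertible partial isometries (MP-partial isometries) in its $L^p$-operator algebra, using that for $p\neq2$ the norm of an $L^p$-space detects disjointness of supports.
For a discrete group $G$, their semigroup is $\TT G\cup\{0\}$.
The adjoint of a homomorphism defined on $A_p(G)$ sends group elements into this semigroup.
In \cite{GPT}, the semigroup law is inherited from the ambient algebra.
Our maps are not known to preserve it, and the main point of this paper is that it can be read off from the norm.

Let $p<2$, and consider the operator of convolution by
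\[
\tfrac12(1+\bar z g)+\tfrac{w}{2}(a-\bar z b)
\]
on $L^p(G)$, where $g,a,b\in G$, $|z|=1$, and $|w|=t$ is small.
If $b=ag$, uniform convexity bounds its norm by $1+O(t^2)$.
If $b\neq ag$, then for suitable $z$ and $w$ an approximate eigenvector of $g$ shows that the norm is at least $1+ct^p$, with $c>0$ depending only on $p$.
The difference between the two exponents gives Theorem~A.
It also gives the $L^p$-version of Pham's theorem, together with a gap in the set of possible norms.

\begin{thmintro}[See Corollary~\ref{cor:Hom}]
Let $G$ and $H$ be locally compact groups, let $p\in(1,\infty)\setminus\{2\}$, and let $\Phi\colon A_p(G)\to B_p(H)$ be a nonzero homomorphism.
The following are equivalent:
\begin{enumerate}
\item $\|\Phi\|<\gamma_p$.
\item $\Phi$ is contractive.
\item There are an open coset $Y\subseteq H$ and a continuous affine map $\varphi\colon Y\to G$ such that $\Phi(u)$ equals $u\circ\varphi$ on $Y$ and vanishes elsewhere, for all $u\in A_p(G)$.
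\end{enumerate}
\end{thmintro}

Here $B_p(G)$ is Runde's $p$-Fourier--Stieltjes algebra \cite{Run05}.
We also obtain Walter's theorem for this algebra and for the algebra $M_p(G)$ of $p$-Herz--Schur multipliers, and we recover the exponent up to passing to its conjugate $p'$.

\begin{thmintro}[See Theorem~\ref{thm:Exponent}]
Let $G$ and $H$ be nontrivial locally compact groups, and let $p,r\in(1,\infty)$ with $p\neq2$.
The following are equivalent:
\begin{enumerate}
\item $A_p(G)$ and $A_r(H)$ are isometrically isomorphic.
\item $B_p(G)$ and $B_r(H)$ are isometrically isomorphic.
\item $M_p(G)$ and $M_r(H)$ are isometrically isomorphic.
\item $G\cong H$ as topological groups, and $r\in\{p,p'\}$.
\end{enumerate}
\end{thmintro}

For $p\neq2$, the closest earlier results that we know of are the following.
Oberlin \cite{Obe} and Herz \cite{Her76} showed that inversion can change convolution norms on finite nonabelian groups.
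This concerns one particular map, whereas Theorem~B treats all maps between all groups.
Runde \cite{Run07} used the geometry of the representation space to show that the idempotents of norm one in $B_p(G)$ are the indicator functions of open cosets, and Lemma~\ref{lma:Upper} is a quantitative estimate in the same spirit.
The use of Rudin--Shapiro polynomials to tell exponents apart is classical; see \cite{CF}.

For finite groups, our criterion allows us to forget the pointwise product as well.

\begin{thmintro}[See Theorem~\ref{thm:Finite}]
For every $p\in(1,\infty)\setminus\{2\}$ there is $\kappa_p>1$ such that any two finite groups $G$ and $H$ are isomorphic whenever the Banach--Mazur distance between $A_p(G)$ and $A_p(H)$ is less than $\kappa_p$.
\end{thmintro}

This fails for $p=2$, since $A(\ZZ_4)$ and $A(\ZZ_2\times\ZZ_2)$ are both linearly isometric to $\ell^1_4$.
We do not know whether the Banach space $A_p(G)$ determines an arbitrary infinite group $G$.

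\section{Products of partial isometries}
\label{sec:Products}

In this section, we fix notation and prove the two estimates described above (Lemma~\ref{lma:Upper} and Proposition~\ref{prp:Lower}).
They combine to a multiplicativity criterion for linear maps between group algebras (Theorem~\ref{thm:Mult}).

\begin{pgr}[Convolution norms]
Let $G$ be a locally compact group with a left Haar measure, and let $p\in(1,\infty)$.
We write $\CC G$ for the group algebra of the abstract group $G$, and $\|f\|_p$ for the $\ell^p$-norm of the coefficients of $f\in\CC G$.
The left regular representation on $L^p(G)$ is denoted by $\lambda_p$, and is extended linearly to $\CC G$.
All duality pairings are bilinear.

For $f,\xi\in\CC G$, we have
\begin{equation}
\label{eq:Discrete}
\|f\xi\|_p\leq\|\lambda_p(f)\|\,\|\xi\|_p.
\end{equation}
Indeed, choose a compact neighborhood $U$ of $1$ whose left translates by the elements of $\supp(\xi)\cup\supp(f\xi)$ are pairwise disjoint, and apply $\lambda_p(f)$ to $\lambda_p(\xi)1_U$.
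\end{pgr}

\begin{pgr}[Algebras of coefficients]
\label{pgr:Algebras}
The algebra $A_p(G)$ consists of the functions
\[
u(g)=\sum_{n}\langle\lambda_p(g)\xi_n,\eta_n\rangle
\]
with $\xi_n\in L^p(G)$, $\eta_n\in L^{p'}(G)$ and $\sum_n\|\xi_n\|\|\eta_n\|<\infty$.
The norm of $u$ is the infimum of these sums.
(Some authors interchange $p$ and $p'$, which does not affect our main results.)
With pointwise operations, $A_p(G)$ is a Banach algebra of continuous functions whose characters are exactly the point evaluations.
For every $g\in G$ and every neighborhood $V$ of $g$, it contains a function with compact support in $V$ that takes the value $1$ at $g$.
See \cite{Her73, Der} for these facts.

A \emph{$QSL_p$-space} is a quotient of a closed subspace of an $L^p$-space.
The algebra $B_p(G)$ consists of the functions $g\mapsto\langle\pi(g)\xi,\eta\rangle$, where $\pi$ is a strongly continuous, isometric representation on a $QSL_p$-space.
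The norm is the infimum of $\|\xi\|\|\eta\|$.
The algebra $M_p(G)$ consists of the functions $u$ for which there are a $QSL_p$-space $E$ and bounded, continuous maps $\xi\colon G\to E$ and $\eta\colon G\to E^*$ with
\begin{equation}
\label{eq:Schur}
u(xy)=\langle\xi(y),\eta(x)\rangle\qquad(x,y\in G).
\end{equation}
The norm is the infimum of $\|\xi\|_\infty\|\eta\|_\infty$.
Both are Banach algebras under pointwise operations, the inclusions
\[
A_p(G)\subseteq B_p(G)\subseteq M_p(G)
\]
are contractive, and $A_p(G)$ is an ideal in $M_p(G)$; see \cite{Her74, Run05, Daw}.

Translations are isometric automorphisms of all three algebras.
Set $\check u(g)=u(g^{-1})$.
Since the dual of a $QSL_p$-space is a $QSL_{p'}$-space, the map $u\mapsto\check u$ is an isometric isomorphism from each of the three algebras onto its counterpart for $p'$.
\end{pgr}

\begin{dfn}
A \emph{$p$-coefficient algebra} on $G$ is a Banach algebra $\calA$ of functions on $G$, with pointwise operations, such that $A_p(G)\subseteq\calA\subseteq M_p(G)$ and both inclusions are contractive.
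For $u\in\calA$ and $f\in\CC G$, we set
\[
\langle u,f\rangle=\sum_{g}u(g)f(g)\andSep
\|f\|_{\calA^*}=\sup\big\{|\langle u,f\rangle|:\|u\|_{\calA}\leq1\big\}.
\]
\end{dfn}

By \eqref{eq:Discrete} and the definition of $A_p(G)$, we have
\begin{equation}
\label{eq:Chain}
\|f\|_p\leq\|\lambda_p(f)\|=\|f\|_{A_p(G)^*}\leq\|f\|_{\calA^*}\leq\|f\|_{M_p(G)^*}.
\end{equation}

\begin{pgr}[Partial isometries]
\label{pgr:PI}
A contraction $a$ in a unital Banach algebra is an \emph{MP-partial isometry} if there is a contraction $b$ such that $aba=a$, $bab=b$, and both $ab$ and $ba$ are hermitian.
For a discrete group $G$, let $\Fp(G)$ be the completion of $\CC G$ in the norm $\|\lambda_p(\cdot)\|$.
By \cite[Lemma~3.8 and Proposition~3.11]{GPT}, for $p\neq2$ the MP-partial isometries in $\Fp(G)$ form the inverse semigroup $\TT G\cup\{0\}$, where
\[
\TT G=\{\omega g:\omega\in\TT,\ g\in G\}\subseteq\CC G.
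\]
We use the notation $\TT G$ for nondiscrete groups as well.
Given $\theta\in\TT G$ and $a,b\in\CC G$, we test the relation $b=a\theta$ with the elements
\[
\tau_{z,w}(\theta,a,b)=\tfrac12(1+\bar z\theta)+\tfrac w2(a-\bar zb)\qquad(z\in\TT,\ w\in\CC).
\]
\end{pgr}

We begin with the estimate that is available when the relation holds.

\begin{lma}
\label{lma:Upper}
Let $H$ be a locally compact group, let $r\in(1,2]$, and let $h,k\in H$.
For all $z\in\TT$ and $w\in\CC$, we have
\[
\|\tau_{z,w}(h,k,kh)\|_{M_r(H)^*}\leq\Big(1+\frac{|w|^2}{r-1}\Big)^{1/2}.
\]
\end{lma}
\begin{proof}
The sharp $2$-uniform convexity inequality (see \cite{BCL}) states that
\[
\Big\|\frac{v_1+v_2}{2}\Big\|^2+(r-1)\Big\|\frac{v_1-v_2}{2}\Big\|^2\leq\frac{\|v_1\|^2+\|v_2\|^2}{2}
\]
for all vectors $v_1,v_2$ in an $L^r$-space.
It passes to subspaces, and it passes to quotients by choosing lifts of $v_1$ and $v_2$ of almost minimal norm.

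Let $u\in M_r(H)$ be given by \eqref{eq:Schur} with $\|\xi\|_\infty,\|\eta\|_\infty\leq1$.
Set $v_1=\xi(1)$ and $v_2=\bar z\xi(h)$.
Then
\[
\big\langle u,\tau_{z,w}(h,k,kh)\big\rangle
=\Big\langle\frac{v_1+v_2}{2},\eta(1)\Big\rangle+w\Big\langle\frac{v_1-v_2}{2},\eta(k)\Big\rangle.
\]
The modulus of this number is at most $\|\frac{v_1+v_2}{2}\|+|w|\|\frac{v_1-v_2}{2}\|$, and the Cauchy--Schwarz inequality gives the stated bound.
\end{proof}

\begin{pgr}[Fourier transforms along cosets]
\label{pgr:Cosets}
Let $g\in G$.
Let $K$ be the cyclic group generated by $g$, with the discrete topology, and let $R$ be a set of representatives for the left cosets of $K$ with $1\in R$.
For $f\in\CC G$ and $\chi\in\widehat K$, define a finitely supported function $f_\chi$ on $R$ by
\[
f_\chi(x)=\sum_{k\in K}f(xk)\chi(k).
\]
Then $1_\chi=\delta_1$ and $(fg)_\chi=\chi(g)f_\chi$.
Applying Plancherel's theorem on each coset, we get
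\begin{equation}
\label{eq:Plancherel}
\int_{\widehat K}\|f_\chi\|_2^2\,d\chi=\|f\|_2^2,
\end{equation}
where $\widehat K$ carries its Haar probability measure.
\end{pgr}

\begin{lma}
\label{lma:Cosets}
In this setting, $\|f_\chi\|_p\leq\|\lambda_p(f)\|$ for every $p\in(1,\infty)$.
\end{lma}
\begin{proof}
Set
\[
\xi_N=N^{-1/p}\sum_{j=0}^{N-1}\chi(g)^{-j}g^j\in\CC K.
\]
If $K$ is finite, take $N=|K|$; then $k\xi_N=\chi(k)\xi_N$ for $k\in K$.
If $K$ is infinite, let $N\to\infty$; then $\|k\xi_N-\chi(k)\xi_N\|_p\to0$ for $k\in K$.
Thus
\[
f\xi_N-\sum_{x\in R}f_\chi(x)\,x\xi_N
\]
vanishes in the first case and tends to zero in the second.
The elements $x\xi_N$, for $x\in R$, are disjointly supported unit vectors, so the sum has norm $\|f_\chi\|_p$.
Now apply \eqref{eq:Discrete}.
\end{proof}

Next we show that a failure of the relation is visible at order $t^p$.

\begin{prp}
\label{prp:Lower}
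Let $G$ be a locally compact group, let $p\in(1,2)$, let $\theta\in\TT G$, and let $a,b\in\CC G$.
For every $t>0$, there are $z\in\TT$ and $w\in\CC$ with $|w|=t$ such that
\[
\big\|\lambda_p(\tau_{z,w}(\theta,a,b))\big\|^p\geq1+(t/2)^p\,\|a\theta-b\|_2^p.
\]
\end{prp}
\begin{proof}
Write $\theta=\omega g$ with $\omega\in\TT$ and $g\in G$, use the notation of Paragraph~\ref{pgr:Cosets}, and set $c=a\theta-b$.
By \eqref{eq:Plancherel}, there is $\chi\in\widehat K$ with $\|c_\chi\|_2\geq\|c\|_2$.
Since $p<2$, it follows that $\|c_\chi\|_p\geq\|c\|_2$.

Set $z=\omega\chi(g)$.
Then $(f\theta)_\chi=zf_\chi$ for all $f\in\CC G$, and therefore
\[
\tau_{z,w}(\theta,a,b)_\chi=\delta_1+\tfrac12 w\bar z\,c_\chi.
\]
Choose $w$ of modulus $t$ such that $w\bar zc_\chi(1)\geq0$.
Using $(1+s)^p\geq1+s^p$ for $s\geq0$, we obtain
\[
\big\|\tau_{z,w}(\theta,a,b)_\chi\big\|_p^p\geq1+(t/2)^p\|c_\chi\|_p^p\geq1+(t/2)^p\|c\|_2^p.
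\]
The result follows from Lemma~\ref{lma:Cosets}.
\end{proof}

\begin{dfn}
For $p\in(1,2)$ and $r\in(1,2]$, set
\[
\gamma(p,r)=\sup_{t>0}\ \big(1+(t/2)^p\big)^{1/p}\Big(1+\frac{t^2}{r-1}\Big)^{-1/2},
\]
and set $\gamma_p=\gamma_{p'}=\gamma(p,p)$.
\end{dfn}

As $t\to0$, the expression under the supremum is $1+p^{-1}(t/2)^p+O(t^2)$.
Hence $\gamma(p,r)>1$.

\begin{thm}
\label{thm:Mult}
Let $G$ and $H$ be locally compact groups, let $p\in(1,2)$, and let $r\in(1,2]$.
Let $\Psi\colon\CC H\to\CC G$ be a linear map with $\Psi(1)=1$, and let $C$ be a constant such that
\[
\|\lambda_p(\Psi(f))\|\leq C\,\|f\|_{M_r(H)^*}\qquad(f\in\CC H).
\]
Let $h,k\in H$, and assume that $\Psi(h)\in\TT G$.
\begin{enumerate}
\item If $C=1$, then $\Psi(kh)=\Psi(k)\Psi(h)$.
\item If $C<\gamma(p,r)$, then $\|\Psi(kh)-\Psi(k)\Psi(h)\|_2<1$.
\end{enumerate}
\end{thm}
\begin{proof}
Set $d=\|\Psi(kh)-\Psi(k)\Psi(h)\|_2$.
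The map $\Psi$ sends $\tau_{z,w}(h,k,kh)$ to $\tau_{z,w}(\Psi(h),\Psi(k),\Psi(kh))$.
By Lemma~\ref{lma:Upper} and Proposition~\ref{prp:Lower},
\[
\big(1+(t/2)^pd^p\big)^{1/p}\leq C\Big(1+\frac{t^2}{r-1}\Big)^{1/2}\qquad(t>0).
\]
If $d\geq1$, this gives $C\geq\gamma(p,r)$, which proves (2).
If $C=1$, it gives $d^p\leq2^pt^{2-p}/(r-1)$ for every $t>0$, so $d=0$.
\end{proof}

For discrete groups, we obtain the following statement about the inverse semigroup of \cite{GPT}.

\begin{cor}
Let $G$ and $H$ be discrete groups, and let $p\in(1,\infty)\setminus\{2\}$.
Every injective, unital, linear contraction $\Psi\colon\Fp(H)\to\Fp(G)$ that preserves MP-partial isometries is multiplicative.
\end{cor}
\begin{proof}
The map $f\mapsto\check f$ is an isometric anti-isomorphism from $\Fp(G)$ onto $F^{p'}_\lambda(G)$ that preserves $\TT G$.
Applying it on both sides, we may assume that $p<2$.
By Paragraph~\ref{pgr:PI}, we have $\Psi(H)\subseteq\TT G$.
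By \eqref{eq:Chain}, part~(1) of Theorem~\ref{thm:Mult} applies to all $h,k\in H$.
\end{proof}

\section{Homomorphisms of small norm}
\label{sec:Hom}

We now apply Theorem~\ref{thm:Mult} to the adjoint of a homomorphism defined on $A_p(G)$.
A single application identifies both the domain of the underlying point map and its algebraic form.

\begin{pgr}[Affine maps]
\label{pgr:Affine}
A nonempty subset $Y$ of a group $H$ is a coset of a subgroup if and only if $YY^{-1}Y\subseteq Y$.
A map $\varphi$ from a coset $Y$ to a group $G$ is \emph{affine} if
\[
\varphi(y_1y_2^{-1}y_3)=\varphi(y_1)\varphi(y_2)^{-1}\varphi(y_3)\qquad(y_1,y_2,y_3\in Y).
\]
Equivalently, $Y=h_0H_0$ and $\varphi(h_0h)=g_0\alpha(h)$ for some $h_0\in H$, $g_0\in G$, a subgroup $H_0\subseteq H$ and a homomorphism $\alpha\colon H_0\to G$.
If $\varphi$ is affine, then so is the map $h\mapsto\varphi(h^{-1})^{-1}$ on $Y^{-1}$.

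We say that a map $\Phi$ between spaces of functions on $G$ and on $H$ is \emph{induced by} $\varphi\colon Y\to G$ if, for every $u$, the function $\Phi(u)$ equals $u\circ\varphi$ on $Y$ and vanishes on $H\setminus Y$.
\end{pgr}

\begin{thm}
\label{thm:Hom}
Let $G$ and $H$ be locally compact groups, let $p\in(1,2)$, and let $r\in(1,2]$.
Every nonzero homomorphism $\Phi\colon A_p(G)\to M_r(H)$ with $\|\Phi\|<\gamma(p,r)$ is induced by a continuous affine map on an open coset in $H$.
\end{thm}
\begin{proof}
Let $Y$ be the set of those $h\in H$ for which the multiplicative functional $u\mapsto\Phi(u)(h)$ is nonzero.
This set is open and nonempty.
For $h\in Y$, the functional is evaluation at a point $\varphi(h)\in G$, so $\Phi$ is induced by $\varphi\colon Y\to G$.
The map $\varphi$ is continuous, because each $u\circ\varphi$ is continuous and the sets $\{u\neq0\}$, for $u\in A_p(G)$, form a basis for the topology of $G$.
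After composing $\Phi$ with left translations on both sides, we may assume that $1\in Y$ and $\varphi(1)=1$.

Define a linear map $\Psi\colon\CC H\to\CC G$ by $\Psi(h)=\varphi(h)$ for $h\in Y$, and $\Psi(h)=0$ for $h\notin Y$.
Then $\langle u,\Psi(f)\rangle=\langle\Phi(u),f\rangle$ for $u\in A_p(G)$ and $f\in\CC H$.
By \eqref{eq:Chain},
\[
\|\lambda_p(\Psi(f))\|\leq\|\Phi\|\,\|f\|_{M_r(H)^*}.
\]
The set $G\cup\{0\}$ is a subsemigroup of $\CC G$ in which distinct elements have $\ell^2$-distance at least $1$.
Part~(2) of Theorem~\ref{thm:Mult} therefore gives
\[
\Psi(kh)=\Psi(k)\Psi(h)\qquad(k\in H,\ h\in Y).
\]
Taking $k\in Y$ shows that $Y$ is closed under products and that $\varphi$ is multiplicative.
Taking $k=h^{-1}$ shows that $\Psi(h^{-1})\neq0$, that is, $h^{-1}\in Y$.
Thus $Y$ is a subgroup and $\varphi$ is a homomorphism.
\end{proof}

In the next result, the implication from (3) to (2) is a standard induction argument, which we include for completeness.

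\begin{cor}
\label{cor:Hom}
Let $G$ and $H$ be locally compact groups, and let $p\in(1,\infty)\setminus\{2\}$.
For a nonzero homomorphism $\Phi$ from $A_p(G)$ to either $B_p(H)$ or $M_p(H)$, the following are equivalent:
\begin{enumerate}
\item $\|\Phi\|<\gamma_p$.
\item $\Phi$ is contractive.
\item $\Phi$ is induced by a continuous affine map on an open coset in $H$.
\end{enumerate}
\end{cor}
\begin{proof}
Clearly (2) implies (1).
For $p<2$, Theorem~\ref{thm:Hom} shows that (1) implies (3).
For $p>2$, conjugate $\Phi$ by $u\mapsto\check u$ and use Paragraph~\ref{pgr:Affine}.

Assume (3).
After translating, $\Phi$ is induced by a continuous homomorphism $\alpha\colon H_0\to G$ on an open subgroup $H_0$.
Let $u\in A_p(G)$ with $\|u\|<1$.
Then $u=\langle\pi(\cdot)\xi,\eta\rangle$ with $\|\xi\|\|\eta\|<1$, where $\pi$ is the $\ell^p$-sum of countably many copies of $\lambda_p$, acting on an $L^p$-space $E$.
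Inducing $\pi\circ\alpha$ from the open subgroup $H_0$ gives a strongly continuous, isometric representation of $H$ on $\ell^p(H/H_0,E)$.
If $\xi$ and $\eta$ are placed at the trivial coset, the resulting coefficient is $\Phi(u)$.
Hence $\|\Phi(u)\|_{M_p(H)}\leq\|\Phi(u)\|_{B_p(H)}<1$, which proves (2).
\end{proof}

\begin{rmk}
We do not claim that $\gamma_p$ is optimal.
However, any valid threshold must tend to $1$ both as $p\to2$ and as $p\to1$.
Indeed, on a finite group the norm of $A_p(G)$ depends continuously on $p$, and it tends to the supremum norm as $p\to1$.
Inversion is isometric at both endpoints, but it is not affine if $G$ is nonabelian.
\end{rmk}

\section{Recovering the group and the exponent}
\label{sec:Iso}

In this section, we deduce Walter's theorem for arbitrary $p$-coefficient algebras (Corollary~\ref{cor:Walter}).
No description of their Gelfand spectra is needed.
We then recover the exponent by computing norms on a cyclic subgroup (Theorem~\ref{thm:Exponent}).

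\begin{thm}
\label{thm:Iso}
Let $G$ and $H$ be locally compact groups, let $p\in(1,2)$, and let $r\in(1,2]$.
Let $\calA$ be a $p$-coefficient algebra on $G$, let $\calB$ be an $r$-coefficient algebra on $H$, and let $\Phi\colon\calA\to\calB$ be an algebra isomorphism with $\|\Phi\|<\gamma(p,r)$.
Then there are $g_0\in G$ and an isomorphism of topological groups $\alpha\colon H\to G$ such that
\begin{equation}
\label{eq:Form}
\Phi(u)(h)=u(g_0\alpha(h))\qquad(u\in\calA,\ h\in H).
\end{equation}
\end{thm}
\begin{proof}
By Theorem~\ref{thm:Hom}, the restriction of $\Phi$ to $A_p(G)$ is induced by a continuous affine map $\varphi\colon Y\to G$ on an open coset $Y$.

\medskip

\textbf{Claim 1:} \emph{We have $Y=H$.}
An open coset is closed.
If $Y\neq H$, there is thus a nonzero $v\in A_r(H)$ that vanishes on $Y$.
Then $v\,\Phi(A_p(G))=0$, and hence $\Phi^{-1}(v)A_p(G)=0$.
Since the functions in $A_p(G)$ have no common zero, we get $v=0$, a contradiction.

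\medskip

We can now write $\varphi(h)=g_0\alpha(h)$ for a continuous homomorphism $\alpha\colon H\to G$.

\medskip

\textbf{Claim 2:} \emph{Formula \eqref{eq:Form} holds.}
Let $u\in\calA$ and $h\in H$.
Choose $u_0\in A_p(G)$ with $u_0(\varphi(h))=1$.
Since $uu_0\in A_p(G)$, we have
\[
\Phi(u)(h)=\Phi(u)(h)\,\Phi(u_0)(h)=\Phi(uu_0)(h)=u(\varphi(h)).
\]

\textbf{Claim 3:} \emph{The map $\alpha$ is bijective and open.}
It is injective because $\Phi$ is surjective and $\calB$ separates points.
Its image is dense, since otherwise $\Phi$ would annihilate a nonzero function in $A_p(G)$.
Let $V$ be a neighborhood of $1$ in $H$.
Choose $v\in A_r(H)$ with $v(1)=1$ and with compact support $L\subseteq V$, and set
\[
U=\big\{g\in G:\Phi^{-1}(v)(g_0g)\neq0\big\}.
\]
By Claim~2, $U$ is an open neighborhood of $1$ with $U\cap\alpha(H)\subseteq\alpha(L)$.
Since $\alpha(H)$ is dense and $\alpha(L)$ is closed, it follows that $U\subseteq\alpha(L)\subseteq\alpha(V)$.
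Thus $\alpha$ is open.
Its image is then an open, dense subgroup, and so equals $G$.
\end{proof}

\begin{cor}
\label{cor:Walter}
Let $p\in(1,\infty)\setminus\{2\}$, and let $\calA$ and $\calB$ be $p$-coefficient algebras on locally compact groups $G$ and $H$.
Every algebra isomorphism $\calA\to\calB$ of norm less than $\gamma_p$ has the form \eqref{eq:Form}.
In particular, $A_p(G)$ and $A_p(H)$ are isometrically isomorphic if and only if $G\cong H$.
\end{cor}
\begin{proof}
For $p<2$, this is Theorem~\ref{thm:Iso}.
For $p>2$, conjugate by $u\mapsto\check u$.
This shows that the isomorphism is induced by a map of the form $h\mapsto\alpha(h)g_0=g_0(g_0^{-1}\alpha(h)g_0)$, which is again of the required kind.
Conversely, an isomorphism of topological groups clearly induces an isometric isomorphism of Fig\`a-Talamanca--Herz algebras.
\end{proof}

\begin{lma}
\label{lma:Flat}
Let $p\in(1,2]$, let $\calA$ be a $p$-coefficient algebra on $G$, and let $K\subseteq G$ be a cyclic subgroup, regarded as a discrete group.
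Let $f\in\CC K$ have exactly $N$ nonzero coefficients, all of modulus one, and assume that $\|\widehat f\|_\infty\leq D\sqrt N$ with $D\geq1$.
Then
\[
N^{1/p}\leq\|f\|_{\calA^*}\leq DN^{1/p}.
\]
\end{lma}
\begin{proof}
The first inequality follows from \eqref{eq:Chain}.
Convolution by $f$ has norm $N$ on $\ell^1(K)$ and norm at most $D\sqrt N$ on $\ell^2(K)$.
By the Riesz--Thorin theorem, it has norm at most $DN^{1/p}$ on $\ell^p(K)$.
The same bound holds on $\ell^p(K,E)$ when $E$ is an $L^p$-space, by Fubini's theorem, and hence when $E$ is a $QSL_p$-space.

Let $u\in M_p(G)$ be given by \eqref{eq:Schur} with $\|\xi\|_\infty,\|\eta\|_\infty\leq1$.
Let $F\subseteq K$ be finite and nonempty, and set $F'=\supp(f)^{-1}F$.
Define $\beta\in\ell^p(K,E)$ by $\beta(x)=\xi(x^{-1})$ for $x\in F'$, and $\beta(x)=0$ otherwise.
For each $y\in F$, we have
\[
\langle(f*\beta)(y),\eta(y)\rangle=\sum_gf(g)\langle\xi(y^{-1}g),\eta(y)\rangle=\langle u,f\rangle.
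\]
Therefore $|F|^{1/p}|\langle u,f\rangle|\leq\|f*\beta\|\leq DN^{1/p}|F'|^{1/p}$.
Take $F=K$ if $K$ is finite, and longer and longer intervals otherwise.
This gives $\|f\|_{M_p(G)^*}\leq DN^{1/p}$, and \eqref{eq:Chain} finishes the proof.
\end{proof}

\begin{thm}
\label{thm:Exponent}
Let $G$ and $H$ be nontrivial locally compact groups, and let $p,r\in(1,\infty)$ with $p\neq2$.
Let $X$ stand for one of the letters $A$, $B$ or $M$.
Then $X_p(G)$ and $X_r(H)$ are isometrically isomorphic if and only if $G\cong H$ and $r\in\{p,p'\}$.
\end{thm}
\begin{proof}
The condition is sufficient by Paragraph~\ref{pgr:Algebras}.
For the converse, the same paragraph allows us to assume that $p<2$ and $r\leq2$.
By Theorem~\ref{thm:Iso}, after a translation the isometric isomorphism is induced by an isomorphism of topological groups $\alpha\colon H\to G$.
In particular,
\[
\|\alpha(f)\|_{X_p(G)^*}=\|f\|_{X_r(H)^*}\qquad(f\in\CC H).
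\]
Fix $h\in H\setminus\{1\}$.
If $f\in\CC\langle h\rangle$ satisfies the assumptions of Lemma~\ref{lma:Flat}, then so does $\alpha(f)$, and we obtain
\[
N^{|1/p-1/r|}\leq D.
\]

If $h$ has finite order $N$, take $f=\sum_{j=0}^{N-1}e^{\pi ij(j+N)/N}h^j$.
Its coefficients are $N$-periodic in $j$ and their nontrivial autocorrelations vanish, so $|\widehat f|=\sqrt N$ and we may take $D=1$.
If $h$ has infinite order, the Rudin--Shapiro polynomials in $h$ satisfy the assumptions with $D=\sqrt2$ and with $N$ any power of $2$.
In either case, $p=r$.
\end{proof}

\section{Linear rigidity for finite groups}
\label{sec:Finite}

For a linear map, there are no characters available to locate the group elements.
We first show that an almost contractive element with one large coefficient is close to an MP-partial isometry (Proposition~\ref{prp:Vertex}).
For finite groups, a counting argument then provides enough such elements for the estimates of Section~\ref{sec:Products} to apply.
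In this section, all groups are discrete and $\|f\|$ stands for $\|\lambda_p(f)\|$.

The next inequality is a quantitative relative of the fact that hermitian operators on $\ell^p$ are diagonal for $p\neq2$.

\begin{prp}
\label{prp:Vertex}
For every $p\in(1,2)$ there is a constant $C_p$ such that, for every group $G$, every $f\in\CC G$ and every $g\in G$, we have
\[
\|f-f(g)g\|\leq C_p\big(\|f\|-|f(g)|\big).
\]
\end{prp}
\begin{proof}
Define a multiplicative bijection $J\colon\CC\to\CC$ by $J(s)=\bar s|s|^{p-2}$ and $J(0)=0$.

\medskip

\textbf{Claim:} \emph{There is a constant $C$, depending only on $p$, such that for all $a,b\in\CC$ there is a random variable $X$ with finitely many values satisfying}
\[
\EE X=a,\quad\EE J(X)=b,\andSep\EE|X|^p\leq C\big(|a|^p+|b|^{p'}\big).
\]
Let $X_1$ and $X_2$ take the value $2$ with probabilities $1/(1+2^{p-1})$ and $1/3$, respectively, and the value $-1$ otherwise.
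Then $\EE J(X_1)=0$ and $\EE X_2=0$.
Since $p\neq2$, the numbers
\[
c_1=\EE X_1=\frac{2-2^{p-1}}{1+2^{p-1}}\andSep c_2=\EE J(X_2)=\frac{2^{p-1}-2}{3}
\]
are nonzero.
Set $s_1=2a/c_1$ and $s_2=J^{-1}(2b/c_2)$, and let $X$ be $s_1X_1$ or $s_2X_2$ according to an independent fair coin.
Since $|s_2|^p=|2b/c_2|^{p'}$, the claim follows.

\medskip

After translating, we may assume that $g=1$.
Set $f_0=f-f(1)1$, and let $\xi,\eta\in\CC G$ satisfy $\|\xi\|_p=\|\eta\|_{p'}=1$.
By the claim, there is a random vector $\zeta$, supported in $\supp(\xi)\cup\supp(\eta)$ and with independent coordinates, such that
\[
\EE\zeta=\xi,\quad\EE(J\circ\zeta)=\eta,\andSep m:=\EE\|\zeta\|_p^p\leq2C.
\]
For $x\neq1$ and $y\in G$, the variables $\zeta(x^{-1}y)$ and $\zeta(y)$ are independent.
Hence
\[
\EE\langle f\zeta,J\circ\zeta\rangle=f(1)\,m+\langle f_0\xi,\eta\rangle.
\]
By H\"older's inequality, the left-hand side has modulus at most $\|f\|\,m$.
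We may multiply $\xi$ by a scalar in $\TT$ at the outset, so that the two terms on the right have the same argument.
Then
\[
|\langle f_0\xi,\eta\rangle|\leq m\big(\|f\|-|f(1)|\big)\leq2C\big(\|f\|-|f(1)|\big).
\]
Taking the supremum over $\xi$ and $\eta$ proves the result with $C_p=2C$.
\end{proof}

If $G$ is finite, then $\Fp(G)$ is the dual of $A_p(G)$ by \eqref{eq:Chain}.
The next result therefore gives Theorem~D, with $\kappa_p=(1+\varepsilon_p)^2$.

\begin{thm}
\label{thm:Finite}
For every $p\in(1,\infty)\setminus\{2\}$ there is $\varepsilon_p>0$ with the following property.
If $G$ and $H$ are finite groups and $\Psi\colon\Fp(H)\to\Fp(G)$ is a linear bijection with $\|\Psi\|,\|\Psi^{-1}\|\leq1+\varepsilon_p$, then $G\cong H$.

If $\Psi$ is isometric, then there are $\theta_0\in\TT G$, a character $\omega\colon H\to\TT$ and a group isomorphism $\alpha\colon H\to G$ such that $\Psi(h)=\omega(h)\,\theta_0\,\alpha(h)$ for all $h\in H$.
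\end{thm}
\begin{proof}
Conjugating by $f\mapsto\check f$, we may assume that $p<2$.
Suppose that $\|\Psi\|,\|\Psi^{-1}\|\leq1+\varepsilon$ with $0\leq\varepsilon\leq1$.
We write $o(1)$ for any quantity whose modulus is bounded by a function of $p$ and $\varepsilon$ alone that vanishes at $\varepsilon=0$ and tends to $0$ as $\varepsilon\to0$.

For $h\in H$, let $m_h$ be the largest modulus of a coefficient of $\Psi(h)$.
Choose $\alpha(h)\in G$ at which it is attained, write that coefficient as $m_h\omega(h)$ with $\omega(h)\in\TT$, and set $\theta(h)=\omega(h)\alpha(h)$.
We have $m_h\leq1+\varepsilon$, and Proposition~\ref{prp:Vertex} gives
\begin{equation}
\label{eq:Near}
\|\Psi(h)-\theta(h)\|\leq C_p(1+\varepsilon-m_h)+|1-m_h|.
\end{equation}

\medskip

\textbf{Claim 1:} \emph{There is $Y\subseteq H$ with $|Y|\geq\frac23|H|$ such that $m_h=1+o(1)$ for $h\in Y$.}
For $g\in G$, H\"older's inequality and \eqref{eq:Chain} give
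\[
1=\sum_{h\in H}\Psi^{-1}(g)(h)\,\Psi(h)(g)\leq(1+\varepsilon)\Big(\sum_{h\in H}|\Psi(h)(g)|^{p'}\Big)^{1/p'}.
\]
We raise this to the power $p'$ and sum over $g$.
Since $|G|=|H|$ and $\|\Psi(h)\|_p\leq1+\varepsilon$, we get
\[
|H|(1+\varepsilon)^{-p'}\leq\sum_{h\in H}\|\Psi(h)\|_{p'}^{p'}\leq(1+\varepsilon)^p\sum_{h\in H}m_h^{p'-p}.
\]
Thus the nonnegative numbers $(1+\varepsilon)^{p'-p}-m_h^{p'-p}$ have average $o(1)$.
At least two thirds of them are at most three times the average.
As $p'>p$, the claim follows.

\medskip

Fix $h_0\in Y$.
Replacing $\Psi$ by $f\mapsto\theta(h_0)^{-1}\Psi(h_0f)$, we may assume that $1\in Y$ and $\theta(1)=1$.

\medskip

\textbf{Claim 2:} \emph{If $m_h=1+o(1)$, then $\|\Psi(kh)-\Psi(k)\theta(h)\|_2=o(1)$ for every $k\in H$.}
Denote this norm by $d$, and let $0<t\leq1$.
By \eqref{eq:Near}, applied to $1$ and to $h$, we have
\[
\big\|\Psi(\tau_{z,w}(h,k,kh))-\tau_{z,w}(\theta(h),\Psi(k),\Psi(kh))\big\|=o(1)
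\]
for all $z$ and $w$.
Proposition~\ref{prp:Lower}, Lemma~\ref{lma:Upper} and \eqref{eq:Chain} now give
\[
1+(t/2)^pd^p\leq\Big((1+\varepsilon)\Big(1+\frac{t^2}{p-1}\Big)^{1/2}+o(1)\Big)^p\leq1+\frac{t^2}{p-1}+o(1),
\]
uniformly in $t$.
Hence $d^p\leq2^pt^{2-p}/(p-1)+t^{-p}o(1)$.
Taking the infimum over $t\in(0,1]$ proves the claim.

\medskip

Since $|Y|>|H|/2$, every $x\in H$ can be written as $x=kh$ with $k,h\in Y$.
By Claim~2 and \eqref{eq:Near}, we have $\|\Psi(x)-\theta(k)\theta(h)\|_2=o(1)$.
Thus $m_x=1+o(1)$ for every $x\in H$.
A second application of Claim~2 and \eqref{eq:Near} yields
\[
\|\Psi(h)-\theta(h)\|=o(1)\andSep\|\theta(kh)-\theta(k)\theta(h)\|_2=o(1)\qquad(h,k\in H).
\]

Elements of $\TT G$ with different supports have $\ell^2$-distance $\sqrt2$.
So $\alpha$ is a homomorphism if $\varepsilon$ is small enough, depending only on $p$.
If $\alpha(h)=1$ for some $h\neq1$, then
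\[
1\leq\|h-\omega(h)1\|\leq(1+\varepsilon)\|\Psi(h)-\omega(h)\Psi(1)\|=o(1),
\]
which is impossible for small $\varepsilon$.
Thus $\alpha$ is injective, and it is bijective because $|G|=|H|$.

Finally, if $\varepsilon=0$, then $\Psi(h)=\omega(h)\alpha(h)$ for all $h\in H$, and $\omega$ is multiplicative.
Undoing the normalization made after Claim~1 gives the stated form.
\end{proof}

\end{document}
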